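\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}
\title[The energy-supercritical wave equation without symmetry]{Global Well-Posedness and Scattering for the Focusing and Defocusing Energy-Supercritical Wave Equation Without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the equation $u_{tt}-\Delta u=\pm|u|^{p-1}u$ in the energy-supercritical regime, with either sign and with no symmetry assumption. We prove that a solution which stays bounded in the critical Sobolev space is global and scatters. The result covers every supercritical power in dimensions $3\le d\le6$. In higher dimensions it covers all odd integer powers and all $p>d/2$. The proof combines concentration compactness with a plane wave analysis of nonradiating solutions and a Carleman estimate, applied on average with respect to an invariant measure.
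\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study real-valued solutions of
\[
\textrm{(NLW)}\qquad u_{tt}-\Delta u=F(u):=\mu|u|^{p-1}u,\qquad (t,x)\in I\times\R^d,\quad d\ge3.
\]
The equation is \emph{focusing} if $\mu=1$ and \emph{defocusing} if $\mu=-1$. Put
\[
a=\tfrac2{p-1},\qquad s_c=\tfrac d2-a,\qquad \cH^s=\dot H^s\times\dot H^{s-1},\qquad \cH=\cH^{s_c},\qquad \vec u=(u,u_t).
\]
The scaling $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves both (NLW) and the norm of $\cH$. The energy
\[
E=\int_{\R^d}\tfrac12u_t^2+\tfrac12|\nabla u|^2-\tfrac{\mu}{p+1}|u|^{p+1}\,dx
\]
scales like the square of the $\cH^1$ norm, so the problem is \emph{energy-supercritical} when $s_c>1$. Throughout, we assume
\begin{equation}\label{hyp}
s_c>1,\quad\text{and either $p$ is an odd integer or } p>\max\{s_c,\tfrac d2-1\}.
\end{equation}
The second condition concerns only the smoothness of $F$, and it follows from the first when $3\le d\le6$. In all cases $p>2$.

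Let $q_c=\frac{(d+1)(p-1)}2$. A \emph{solution} is a distributional solution with $\vec u\in C(J;\cH)$ and $u\in L^{q_c}(J\times\R^d)$ for each compact $J\subset I$. We write $\cW(t)$ for the free wave group acting on pairs.

\begin{theorem}\label{main}
Let $d\ge3$ and $\mu=\pm1$, and assume \eqref{hyp}. For every $A>0$ there is $C(A)<\infty$ such that any solution $u:I\times\R^d\to\R$ with $\sup_{t\in I}\|\vec u(t)\|_{\cH}\le A$ satisfies
\[
\|u\|_{L^{q_c}_{t,x}(I\times\R^d)}\le C(A).
\]
Moreover, if $I\ni0$ is the maximal interval of existence and $\vec u$ is bounded in $\cH$ on $[0,\sup I)$, then $\sup I=\infty$ and there is $\vec u_+\in\cH$ with
\[
\lim_{t\to\infty}\|\vec u(t)-\cW(t)\vec u_+\|_{\cH}=0.
\]
The same holds for negative times.
\end{theorem}

The case $\mu=-1$, $p=3$, $d\ge6$ is the theorem of Bulut \cite{B2}, our point of departure. For the defocusing equation, the first result of this kind is due to Kenig and Merle \cite{KM2}, for radial data in $d=3$. Killip and Visan treated general data for $d=3$ and odd $p$ \cite{KV1}, and radial data in all dimensions for a range of $p$ \cite{KV2}. The cubic equation in $d=5$ is treated in \cite{B3}; for $d=4$ see \cite{MWZ}.

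For the focusing equation, the earlier results known to us all require radial symmetry. They are due to Duyckaerts, Kenig and Merle \cite{DKM1} for $d=3$, to Dodson and Lawrie \cite{DL} for $d=5$, and to Camliyurt and Kenig \cite{CK} for odd $d\ge7$. Theorem \ref{main} removes the symmetry assumption and the restriction to odd dimensions. In the defocusing case it extends the nonradial theory to all the pairs $(d,p)$ in \eqref{hyp}.

The condition $s_c>1$ is sharp for $\mu=1$, since the energy-critical equation has stationary solutions. The a priori bound cannot be dropped for either sign. For $\mu=1$ there is ODE blow-up. For $\mu=-1$, blow-up from smooth data was recently proved by Cadiot, Ionescu and Palasek \cite{CIP} for $(d,p)=(10,5)$, and by Shao, Wei and Zhang \cite{SWZ} for $d\ge4$ and large odd $p$.

Two natural extensions are not proved here. For a solution that does not scatter we obtain $\limsup\|\vec u(t)\|_\cH=\infty$, whereas for radial solutions in $d=3$ the full limit is known to be infinite \cite{DR,DY}. Also, for $d\ge7$ we do not reach the small noninteger powers for which \cite{KV2} treats radial defocusing solutions.

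The focusing equation has no Morawetz estimate, and we replace it by a rigidity argument. We show that a soliton-like solution cannot be stationary in any moving frame, while unique continuation from infinity forces it to be stationary on average. The analogous rigidity question for the energy-critical equation was studied in \cite{DKM2}, and was recently settled in $d=3$ by Chen, Holmer and Shen \cite{CHS}. We do not use those results.

\subsection*{Organization of the paper}
Section 2 fixes notation, and Section 3 outlines the proof. Section 4 contains the local theory, and Section 5 the consequences of finite speed of propagation. Finite time blow-up is excluded in Section 6. Section 7 proves additional decay, which is used in Sections 8 and 9 to exclude the soliton and the cascade. The Appendix contains the reduction to these scenarios and the Carleman estimate.

\section{Preliminaries}

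The letters $M,N$ denote dyadic numbers, and $M\sim N$ means that $M/N$ is bounded above and below. We write $u_N=P_Nu$ and $u_{\le N}=P_{\le N}u$ for the Littlewood--Paley pieces of $u$, and set
\[
B_N(\vec f)=\|P_N\vec f\|_\cH .
\]
A bound containing an exponent $-n$ is asserted for every $n$.

A pair $(q,r)$ is \emph{admissible} if $q\ge2$, $2\le r<\infty$ and $\frac1q\le\frac{d-1}2(\frac12-\frac1r)$. If $u_{tt}-\Delta u=f$ and $(q,r)$, $(q_0,r_0)$ are admissible, the Strichartz estimates \cite{GV,KT} give
\begin{multline}\label{str}
\|P_N\vec u\|_{L^\infty_t\cH}+N^{\frac1q+\frac dr-a}\|u_N\|_{L^q_tL^r_x}\\
\lesssim B_N(\vec u(t_0))+N^{s_c-1+\varrho}\|f_N\|_{L_t^{q_0'}L_x^{r_0'}},\qquad \varrho=\tfrac d2-\tfrac d{r_0}-\tfrac1{q_0}.
\end{multline}

We use the Leibniz rule in Besov spaces and the following chain rule \cite[Lemma 3.4]{GOV}, \cite{NO}. Let $G(z)=|z|^b$ or $|z|^{b-1}z$ with $b>1$, and let $0<s<b$. If $2\le r_1,r_2<\infty$ and $\frac1\rho=\frac1{r_1}+\frac{b-1}{r_2}<1$, then
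\begin{equation}\label{chain}
\|G(f)\|_{\dot B^s_{\rho,2}}\lesssim\|f\|_{\dot B^s_{r_1,2}}\|f\|_{\dot B^0_{r_2,2}}^{b-1}.
\end{equation}
When $G$ is a polynomial, this holds for all $s>0$ by the Leibniz rule.

Fix a smooth $\psi$ with $\psi=0$ for $|x|\le\frac12$ and $\psi=1$ for $|x|\ge1$, and let $\psi_R=\psi(\cdot/R)$. The product rule and scaling give
\begin{equation}\label{cut}
\|\psi_Rf\|_{\dot H^s}\lesssim\|f\|_{\dot H^s}+R^{\sigma-s}\|f\|_{\dot H^\sigma},\qquad \sigma\le s,\quad|\sigma|<\tfrac d2.
\end{equation}

We next introduce a plane wave representation. Let $X=L^2(S^{d-1})$, $k=\lceil a\rceil\in\{1,2\}$ and $m=d-1-k$. For $\vec f=(f_0,f_1)\in\cH$, define
\[
\Phi[\vec f](\lambda,\omega)=\lambda^m\big(\hat f_1(\lambda\omega)-i\lambda\hat f_0(\lambda\omega)\big),\qquad\lambda\in\R,\quad\omega\in S^{d-1}.
\]
The values at $(\lambda,\omega)$ and $(-\lambda,-\omega)$ determine $\hat f_0(\lambda\omega)$ and $\hat f_1(\lambda\omega)$. For $\phi:\R\to X$, put $[\phi]_N^2=N^{-1}\int_{N\le|\lambda|<2N}\|\phi\|_X^2\,d\lambda$. By Plancherel,
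\begin{equation}\label{planch}
N^{k-a}[\Phi[\vec f]]_N\lesssim\sum_{M\sim N}B_M(\vec f),\qquad B_N(\vec f)\lesssim\sum_{M\sim N}M^{k-a}[\Phi[\vec f]]_M .
\end{equation}
Since $0\le k-a<1$, the function $\Phi[\vec f]$ is locally integrable and tempered. Let $h[\vec f](s)$ be its inverse Fourier transform in $\lambda$. This is an $X$-valued distribution, which depends weakly continuously on $\vec f\in\cH$. Up to a constant it equals $\partial_s^m(\mathcal Rf_1-\partial_s\mathcal Rf_0)$, where $\mathcal R$ is the Radon transform. We have
\begin{gather}
\Phi[\cW(t)\vec f]=e^{-i\lambda t}\Phi[\vec f],\qquad h[\cW(t)\vec f](s)=h[\vec f](s-t),\label{transport}\\
\operatorname{supp}\vec f\subset\{|x|\le\rho\}\ \Longrightarrow\ \operatorname{supp}h[\vec f]\subset\{|s|\le\rho\}.\label{support}
\end{gather}
If $\chi$ is smooth and $\chi'$ has compact support, then multiplying $h$ by $\chi(s)$ amounts to convolving $\Phi$ with a distribution $\Gamma$. This convolution is bounded on $L^2(\R;X)$, and
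\begin{equation}\label{kernel}
|\Gamma^{(j)}(\lambda)|\lesssim|\lambda|^{-1-j}\av{\lambda}^{-n}\qquad(\lambda\ne0).
\end{equation}

\section{Overview of the proof of Theorem \ref{main}}

\subsection{Minimal blow-up solutions and three scenarios}
We call a solution with maximal interval $I$ \emph{almost periodic} if there are a compact set $K\subset\cH\setminus\{0\}$ and functions $N:I\to\R^+$, $x:I\to\R^d$ such that
\[
\Big(N(t)^{-a}u\big(t,x(t)+\tfrac{\cdot}{N(t)}\big),\ N(t)^{-a-1}u_t\big(t,x(t)+\tfrac\cdot{N(t)}\big)\Big)\in K\quad\text{for all }t\in I.
\]
We write $\vec u^c(t)=\vec u(t,x(t)+\cdot)$.

\begin{theorem}\label{three}
If Theorem \ref{main} fails, there is an almost periodic solution of one of the following types:
\begin{itemize}
\item (finite time blow-up) $\sup I<\infty$;
\item (soliton-like) $I=\R$ and $N(t)\equiv1$;
\item (low-to-high frequency cascade) $I=\R$, $\inf N(t)\ge1$, and $N(t)$ is unbounded both as $t\to\infty$ and as $t\to-\infty$.
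\end{itemize}
\end{theorem}

This reduction follows Kenig--Merle \cite{KM1,KM2}, Killip--Tao--Visan \cite{KTV} and Killip--Visan \cite{KV0}. We prove it in the Appendix, since we need it in greater generality than in those papers.

\subsection{The contradiction}
Finite time blow-up is excluded by Levine's concavity argument \cite{Lev}. In the other two scenarios we first show that the energy is finite. In \cite{B2} this is done by the double Duhamel technique, which is the source of the restriction $d\ge6$. We use instead that, outside a bounded interval of $s$, the function $h[\vec u^c(t)]$ is a nonlinear expression in a small solution. This gives an expansion of $\Phi[\vec u^c(t)]$ at $\lambda=0$, whose singular terms are removed by comparing different times. The step is related to the channels of energy of \cite{DKM1}, and to the description of nonradiating waves by the Radon transform in \cite{CL}.

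The cascade is then excluded by a virial identity. For the soliton we show, in order:
\begin{itemize}
\item $x(t)$ has an asymptotic velocity $\ell$ with $|\ell|<1$, and $w=u_t+\ell\cdot\nabla u$ has positive mean square;
\item $u$ is bounded and decays pointwise away from $x(t)$;
\item $x(t)=\ell t+O(1)$;
\item $w$ has zero mean square, which is a contradiction.
\end{itemize}
The virial computation in the first step is modelled on the energy-critical case \cite{KM1,DKM2}. The second step uses an incoming/outgoing decomposition in the spirit of Enss \cite{Enss}. The last is a version of Kato's theorem on the absence of embedded eigenvalues \cite{Kato}. The idea of applying unique continuation from infinity to a time derivative appears, for time-periodic solutions, in \cite{AS}; see also \cite{ASS}.

\section{Review of the local theory}

\subsection{Local well-posedness and stability}
Define $r,\tilde r$ by $\frac dr=\frac d2-1-\frac1p$ and $\frac d{\tilde r}=a-\frac1p$, and set
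\[
Z=\dot B^{s_c-1}_{r,2}\subset\dot B^0_{\tilde r,2}\subset L^{\tilde r},\qquad Y(I)=L^p(I;Z).
\]
Since $p>2$, the pair $(p,r)$ lies in the interior of the admissible range. By \eqref{str}, the norms of $u$ in $Y$ and $L^{q_c}_{t,x}$, and of $\vec u$ in $L^\infty_t\cH$, are bounded by $\|\vec u(t_0)\|_\cH+\|u_{tt}-\Delta u\|_{L^1_t\dot H^{s_c-1}}$.

Write $F(f)-F(g)=(f-g)\int_0^1F'(g+\theta(f-g))\,d\theta$ and note that $\frac1r+\frac{p-1}{\tilde r}=\frac12$. The Leibniz rule and \eqref{chain} for $F'$, which applies by \eqref{hyp}, give
\begin{equation}\label{lip}
\|F(f)-F(g)\|_{\dot H^{s_c-1}}\lesssim(\|f\|_Z+\|g\|_Z)^{p-1}\|f-g\|_Z .
\end{equation}
The contraction principle and subdivision of the time interval now yield the usual statements.
\begin{itemize}
\item If a free wave is small in $Y(I)$, the solution with the same data exists on $I$ and is small in $Y(I)$. The data may be prescribed at $t=\pm\infty$.
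\item Data of norm $\eta\le\eta_0$ give a global solution with $\|u\|_{Y(\R)}\lesssim\eta$ and $\|\vec u(t)\|_\cH\sim\eta$. We call such solutions \emph{small}.
\item If $I$ is maximal and $\|u\|_{Y([0,\sup I))}<\infty$, then $\sup I=\infty$ and $u$ scatters.
\item (Stability.) Suppose that $\|\tilde u\|_{Y(I)}\le L$, that $\tilde u$ solves (NLW) up to an error of size $\epsilon\le\epsilon(L)$ in $L^1_t\dot H^{s_c-1}$, and that its data are $\epsilon$-close in $\cH$ to those of $u$. Then $u$ exists on $I$ and is $C(L)\epsilon$-close to $\tilde u$ in $Y\cap L^\infty_t\cH$.
\end{itemize}
The difference $z$ of two solutions obeys $z_{tt}-\Delta z=Vz$ with $V\in L^{(d+1)/2}_{t,x}$. The $L^{2(d+1)/(d-1)}_{t,x}$ Strichartz estimate on truncated cones therefore gives uniqueness and finite speed of propagation. In particular, every solution lies locally in $Y$.

\subsection{A frequency-localized estimate}
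Let $(q_0,r_0)=(2,\frac{2(d-1)}{d-3})$ if $d\ge4$, and $(q_0,r_0)=(3,6)$ if $d=3$. The corresponding $\varrho$ in \eqref{str} lies in $(\frac12,1)$.

For a solution $u\in Y(I)$, let $D_N$ be the infimum of
\[
N^{s_c-1}\|f\|_{L^1_tL^2_x}+N^{s_c-1+\varrho}\|g\|_{L^{q_0'}_tL^{r_0'}_x}
\]
over all decompositions $P_NF(u)=f+g$. Let $c_N$ be the maximum of the left side of \eqref{str} over the three pairs used in the next proof. Then
\begin{equation}\label{cD}
c_N\lesssim B_N(\vec u(t_0))+D_N,\qquad B_N\Big(\int_J\cW(-t)(0,F(u(t)))\,dt\Big)\lesssim D_N
\end{equation}
for every subinterval $J\subset I$. Also $D_N\lesssim\|P_NF(u)\|_{L^1_t\dot H^{s_c-1}}$, so $(c_N)\in l^2$.

\begin{lemma}\label{env}
There are $\gamma_0\in(s_c-\frac12,s_c)$, $\gamma_1>a$ and $\delta_0>0$ with the following property. Set
\[
\kappa(\theta)=\min(\theta^{\gamma_0},\theta^{-\gamma_1}),\quad(\kappa*b)_N=\sum_M\kappa(\tfrac NM)b_M,\quad\tilde c_N=\sum_{M\le N}(\tfrac MN)^{\delta_0}c_M.
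\]
Then
\begin{equation}\label{E}
D_N\lesssim\sum_M\kappa(\tfrac NM)\,\tilde c_{\max(M,N)}^{\,p-1}\,c_M .
\end{equation}
If $\|\vec u(t_0)\|_\cH\le\eta\le\eta_0$ and $B_N=B_N(\vec u(t_0))$, then
\begin{equation}\label{Esmall}
\|\tilde c\|_{l^2}\lesssim\eta,\qquad c\lesssim\kappa*B,\qquad D\lesssim\eta^{p-1}\kappa*B .
\end{equation}
\end{lemma}

\begin{proof}
Write $F(u)=F(u_{\le N})+\sum_{M>N}G_M$, where $G_M=F(u_{\le M})-F(u_{\le M/2})$.

Define $q_3=(p-1)q_0'$ and $\frac{p-1}{r_3}=\frac12-\frac1{r_0}$. Then $q_3\ge2$ and $\frac1{q_3}+\frac{d-1}{2r_3}=\frac1{p-1}<\frac{d-1}4$, so $(q_3,r_3)$ is admissible. Moreover $a-\frac1{q_3}-\frac d{r_3}=\frac{1-\varrho}{p-1}$. Take $\delta_0$ smaller than this number. We have $|G_M|\lesssim|u_M|(|u_{\le M}|+|u_{\le M/2}|)^{p-1}$. Placing $u_M$ in $L^\infty_tL^2_x$ and the other factors in $L^{q_3}_tL^{r_3}_x$ gives
\[
N^{s_c-1+\varrho}\|G_M\|_{L^{q_0'}_tL^{r_0'}_x}\lesssim(\tfrac NM)^{s_c-1+\varrho}\,c_M\,\tilde c_M^{\,p-1}.
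\]

Next define $\frac d{r_1}=\frac dr+(p-1)\delta_0$ and $\frac d{r_2}=\frac d{\tilde r}-\delta_0$. The pairs $(p,r_1)$ and $(p,r_2)$ are admissible for small $\delta_0$. By \eqref{hyp}, we may use \eqref{chain} for $F$ with some $s>\frac d2-1$. This yields
\begin{align*}
N^{s_c-1}\|P_NF(u_{\le N})\|_{L^1_tL^2_x}&\lesssim N^{s_c-1-s}\|u_{\le N}\|_{L^p_t\dot B^s_{r_1,2}}\|u_{\le N}\|_{L^p_t\dot B^0_{r_2,2}}^{p-1}\\
&\lesssim\tilde c_N^{\,p-1}\sum_{M\le N}(\tfrac MN)^{s+1-s_c-(p-1)\delta_0}c_M .
\end{align*}
For small $\delta_0$ the last exponent exceeds $a$. Hence \eqref{E} holds, and it even holds for a kernel $\kappa^+$ whose exponents are slightly larger than $\gamma_0,\gamma_1$.

For small data, $\|c\|_{l^2}\lesssim\eta$ by \eqref{cD} and \eqref{lip}. Thus $c\lesssim B+\eta^{p-1}\kappa^+*c$. Convolve with $\kappa$, use $\kappa*\kappa^+\lesssim\kappa$, and absorb the last term. This gives $\kappa*c\lesssim\kappa*B$, and \eqref{Esmall} follows.
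\end{proof}

\section{Finite speed of propagation}

Let $u$ be almost periodic and $0<\eta\le\eta_0$. By compactness and \eqref{cut}, there is $R(\eta)$ such that $\|\psi_R\vec u^c(t)\|_\cH\le\eta$ whenever $RN(t)\ge R(\eta)$. As in \cite{KM2,B2}, let $v^{t,R}$ be the small solution with data $\psi_R(\cdot-x(t))\vec u(t)$ at time $t$. Then
\begin{equation}\label{ext}
\vec u(t')=\vec v^{\,t,R}(t')\quad\text{on }\{|x-x(t)|>R+|t-t'|\}.
\end{equation}
In this region $\vec u(t')$ is $O(\eta)$ in $L^{d/a}\times L^{d/(a+1)}$, by Sobolev embedding. Since $0\notin K$, the same norm of $\vec u(t')$ is bounded below on a ball $B(x(t'),C/N(t'))$. Taking $\eta$ small, we conclude that
\begin{equation}\label{speed}
|x(t)-x(t')|\le|t-t'|+\tfrac C{N(t)}+\tfrac C{N(t')}.
\end{equation}

The next lemma is a localized form of the reduced Duhamel formula of \cite{TVZ,KV1}.

\begin{lemma}\label{norad}
Let $u$ be global and almost periodic, with $\inf N(t)>0$. Let $v$ be a small solution such that $\vec u(t_0)-\vec v(t_0)$ is supported in $\{|x|\le\rho\}$, and set
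\[
\vec d_\pm=-\int_{t_0}^{\pm\infty}\cW(t_0-t)(0,F(v(t)))\,dt .
\]
Then $h[\vec u(t_0)]=h[\vec d_\pm]$ on $\{\pm s>\rho\}$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and the sign $+$. We first claim that $\cW(-T)\vec u(T)\rightharpoonup0$ as $T\to\infty$. Pair $\vec u(T)$ with $\cW(T)\vec\varphi$, where the Fourier transform of $\vec\varphi$ lies in $C_c^\infty(\R^d\setminus\{0\})$. The part $\psi_R\vec u^c(T)$ contributes $O(\eta)$. The rest is bounded in $L^1$, so its contribution tends to zero by the dispersive estimate. This proves the claim.

On the other hand, $\cW(-T)\vec v(T)\to\vec v(0)-\vec d_+$. Since $(\vec u-\vec v)(T)$ is supported in $\{|x|\le\rho+T\}$, \eqref{transport} and \eqref{support} give $h[\cW(-T)(\vec u-\vec v)(T)]=0$ for $s>\rho$. Letting $T\to\infty$, we get $h[\vec v(0)]=h[\vec d_+]$ for $s>\rho$. Finally, $h[\vec u(0)]=h[\vec v(0)]$ there, by \eqref{support}.
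\end{proof}

We will also use the local conservation laws. Set
\[
G=\tfrac\mu{p+1}|u|^{p+1},\quad\mathcal L=\tfrac12(u_t^2-|\nabla u|^2)+G,\quad e=u_t^2-\mathcal L,\quad\pi=-u_t\nabla u .
\]
Then
\begin{equation}\label{laws}
\begin{gathered}
\partial_te+\nabla\cdot\pi=0,\qquad\partial_t\pi_i+\partial_j(\partial_iu\,\partial_ju+\delta_{ij}\mathcal L)=0,\\
\partial_t(uu_t)-\nabla\cdot(u\nabla u)=u_t^2-|\nabla u|^2+(p+1)G.
\end{gathered}
\end{equation}
These follow by mollification, because locally $\vec u\in C_t(H^1\times L^2)$ and $u\in L^p_tL^{2p}_x$. If $\vec u$ is bounded in $\cH^1\cap\cH$, then $E=\int e\,dx$ and $P=\int\pi\,dx$ are conserved. If $\vec u$ is also bounded in $\cH^{1/2}$, then for either sign of $\mu$,
\begin{equation}\label{virial}
\tfrac d{dt}\av{u,u_t}=\tfrac{p+3}2\|u_t\|_2^2+\tfrac{p-1}2\|\nabla u\|_2^2-(p+1)E.
\end{equation}

\section{Finite time blow-up solution}

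\begin{proposition}\label{finite}
There is no almost periodic solution with $T=\sup I<\infty$.
\end{proposition}

\begin{proof}
The local existence time is uniform on $K$, so $N(t)\to\infty$ as $t\to T$. By \eqref{speed}, $x(t)$ converges to some point $x_*$. Fix $t'$ and apply \eqref{ext} with $R=R(\eta)/N(t)$. Let $t\to T$ and then $\eta\to0$. This shows that $\vec u(t')$ is supported in $\{|x-x_*|\le T-t'\}$.

By H\"older's inequality, $|E|\lesssim(T-t)^{2(s_c-1)}$, so $E=0$. Likewise $y(t)=\|u(t)\|_2^2\to0$ as $t\to T$. By \eqref{virial} and Cauchy--Schwarz, $yy''\ge\frac{p+3}4(y')^2$. Hence $y^{-(p-1)/4}$ is concave on each component of $\{y>0\}$. It tends to $+\infty$ at the right endpoint of such a component, which is finite. A concave function cannot do this. Thus $u\equiv0$, contradicting $0\notin K$.
\end{proof}

\section{Additional decay}

\begin{theorem}\label{decay}
Let $u$ be global and almost periodic, with $\inf N(t)>0$. Then $\vec u\in L^\infty_t\cH^\sigma$ for all $\sigma\in(\frac12,s_c]$. Moreover, there is $\sigma_0\in(0,\frac12)$ such that
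\begin{equation}\label{diff}
\sup_{t,t'}\|\vec u^c(t)-\vec u^c(t')\|_{\cH^{\sigma_0}}<\infty .
\end{equation}
\end{theorem}

Let $A=\|\vec u\|_{L^\infty_t\cH}$, and let $\eta$ be a small constant depending only on $d$ and $p$. After rescaling $u$, we may assume that $\|\psi\vec u^c(t)\|_\cH\le\eta$ for all $t$. In this section $\phi_t=\Phi[\vec u^c(t)]$, and $c_N$, $D_N$ refer to $v^{t,1}$ on $\R$. All estimates are uniform in $t$. Since $(1-\psi)\vec u^c(t)$ is bounded in $L^1$ and in $\cH$, and $d-1-a>s_c$, we have
\begin{equation}\label{data}
B_N(\psi\vec u^c(t))\le B_N(\vec u(t))+C_A\min(N,1)^{s_c}.
\end{equation}

\begin{lemma}\label{expand}
Let $b_M=M^{a-k}D_M$. Suppose that $J\ge0$ is an integer and $\sum_{M\le1}M^{1-J}b_M<\infty$. Then $\phi_t=\sum_{0\le j<J}\alpha_j(t)\lambda^j+r_t$, where $\alpha_j(t)\in X$ and, for $N\le1$,
\[
[r_t]_N\le C_AN^J+C\sum_{M\le N}(\tfrac NM)^{J-1}b_M+C\sum_{N<M\le1}(\tfrac NM)^Jb_M .
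\]
The constant $C$ depends only on $d$, $p$ and $J$.
\end{lemma}

\begin{proof}
Translate so that $x(t)=0$. Take a smooth partition $1=\chi_-+\chi_0+\chi_+$ with $\chi_0$ compactly supported and $\chi_\pm$ supported in $\{\pm s>1\}$. By Lemma \ref{norad},
\[
\phi_t=\Gamma_0*\phi_t+\Gamma_+*\Phi[\vec d_+]+\Gamma_-*\Phi[\vec d_-].
\]
Here $\Gamma_0$ is a Schwartz function. The first term is therefore smooth, with derivatives of size $O(A)$, and we expand it by Taylor's formula.

Let $g_M$ be the restriction of $\Phi[\vec d_\pm]$ to $M\le|\lambda|<2M$. By \eqref{cD} and \eqref{planch}, $[g_M]_M\lesssim b'_M:=\sum_{M'\sim M}b_{M'}$. By \eqref{kernel}, the $j$-th derivative of $\Gamma_\pm*g_M$ is $O(M^{-j}\av M^{-n}b_M')$ on $|\lambda|\le M/2$. Let $Q_M$ be the Taylor polynomial of $\Gamma_\pm*g_M$ at $0$ of degree less than $J$, with $Q_M=0$ if $J=0$. By hypothesis $\sum_MQ_M$ converges. Furthermore,
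\[
[\Gamma_\pm*g_M-Q_M]_N\lesssim
\begin{cases}
(N/M)^J\av M^{-n}b'_M,&M\ge4N,\\
(N/M)^{J-1}b'_M,&M<4N.
\end{cases}
\]
The first bound is Taylor's theorem. For the second we estimate the two terms separately, using $L^2$ boundedness when $M\sim N$ and \eqref{kernel} when $M\ll N$. Summing over $M$ proves the lemma.
\end{proof}

\begin{lemma}\label{first}
There is $\gamma>0$ such that $\sup_tB_N(\vec u(t))\lesssim N^\gamma$.
\end{lemma}

\begin{proof}
Take $0<\gamma<\min(\gamma_0,1)$, and also $\gamma<k-a$ if $a\ne1$. Fix $t$ and $\epsilon>0$, and put
\[
w_N=N^\gamma+\epsilon,\qquad\Theta=\sup_NB_N(\vec u(t))/w_N<\infty .
\]
By \eqref{data} and \eqref{Esmall}, $c_N\lesssim(C_A+\Theta)w_N$. Then \eqref{E} gives
\[
D_N\lesssim(C_A+\Theta)\,w_N\,\eta_N,\qquad\eta_N=\sum_{M\ge N}(\tfrac NM)^{\gamma_0-\gamma}\tilde c_M^{\,p-1}\lesssim\eta^{p-1}.
\]

If $a\ne1$, we apply Lemma \ref{expand} with $J=0$. Since $\gamma<k-a<1$, we get for $N\le1$
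\begin{equation}\label{absorb}
N^{k-a}[\phi_t]_N\le C_AN^\gamma+C\eta^{p-1}(C_A+\Theta)w_N .
\end{equation}

If $a=1$, then $p=3$, and the $l^2$ bound in \eqref{Esmall} gives $\sum_N\eta_N\lesssim\eta^2$. Since $w_N$ is increasing, it follows that $\sum_{M\le N}D_M\lesssim\eta^2(C_A+\Theta)w_N$. We apply Lemma \ref{expand} with $J=1$. Both $[r_t]_N$ and $[\phi_t]_N$ tend to zero as $N\to0$, so $\alpha_0(t)=0$. Hence \eqref{absorb} holds in this case too.

By \eqref{planch}, we obtain $\Theta\le C_A+C\eta^{p-1}\Theta$. For small $\eta$ this bounds $\Theta$ independently of $t$ and $\epsilon$. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Let $\gamma^*>0$ be the supremum of those $\gamma<\gamma_0$ for which $\sup_tB_N(\vec u(t))\lesssim N^\gamma$. If $\gamma^*>s_c-\frac12$, we are done. So assume $\gamma^*\le s_c-\frac12$.

\emph{Step 1: the leading term.} Let $\gamma<\gamma^*$. By \eqref{data} and \eqref{Esmall}, $c_N+\tilde c_N\lesssim\min(N,1)^\gamma$. Then \eqref{E} gives $D_N\lesssim N^{\gamma'}$ for $N\le1$ and every $\gamma'<\min(p\gamma,\gamma_0)$. Hence $D_N\lesssim N^{\gamma^*+\delta}$ for all small $\delta>0$.

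Put $\theta=a-k+\gamma^*>-1$, and take $\delta$ so small that $(\theta,\theta+\delta]$ contains no integer. Apply Lemma \ref{expand} with $J=\lfloor\theta\rfloor+1$. The coefficients with $j<\theta$ vanish, by the definition of $\gamma^*$. Thus
\begin{equation}\label{lead}
[\phi_t-\alpha(t)\lambda^\theta]_N\lesssim N^{\theta+\delta}\qquad(N\le1),
\end{equation}
where $\alpha(t)=0$ unless $\theta$ is an integer. By the maximality of $\gamma^*$, $\alpha$ is not identically zero. So $a+\gamma^*$ is an integer.

\emph{Step 2: the nonlinearity at a fixed time.} Let $\iota=0$ if $d=3$ and $\iota=1$ if $d\ge4$. We claim that, after decreasing $\delta$,
\begin{equation}\label{fixed}
B_N\big((0,F(u(t)))\big)\lesssim N^{\iota+\gamma^*+\delta}\qquad(N\le1).
\end{equation}
If $d=3$, then $F(u)$ is bounded in $L^{3/(a+2)}$. Bernstein's inequality bounds the left side by $N$, and $\gamma^*\le1-a$.

If $d\ge4$, put $s=s_c-\gamma^*+\delta-\frac14>0$ and
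\[
\tfrac d{r_1}=\tfrac d2-\tfrac14,\qquad\tfrac d{r_2}=a+\tfrac{2\delta}{p-1},\qquad\tfrac d\rho=\tfrac d2+\tfrac74+2\delta<d .
\]
By Sobolev embedding, $u$ is bounded in $\dot B^s_{r_1,2}\cap\dot B^0_{r_2,2}$. By \eqref{chain}, $F(u)$ is bounded in $\dot B^s_{\rho,2}$. Bernstein's inequality bounds the left side of \eqref{fixed} by $N^{s_c-1+\frac74+2\delta-s}=N^{1+\gamma^*+\delta}$.

\emph{Step 3: comparing two times.} Take $x(0)=0$. Then $\Phi[\vec u(t)]=e^{-i\lambda\omega\cdot x(t)}\phi_t$. Duhamel's formula, together with \eqref{transport}, \eqref{lead} and \eqref{fixed}, gives
\begin{equation}\label{compare}
\big[e^{-i\lambda\omega\cdot x(t)}\alpha(t)-e^{-i\lambda t}\alpha(0)\big]_N\lesssim N^\delta(1+|t|N^\iota).
\end{equation}
Letting $N\to0$ with $t$ fixed shows that $\alpha(t)=\alpha$ is independent of $t$.

If $d=3$, the integer $a+\gamma^*$ lies in $(0,1]$, so $\gamma^*=s_c-\frac12$. This is the first assertion of the theorem. The leading terms in \eqref{lead} cancel in $\phi_t-\phi_{t'}$, and this gives \eqref{diff}.

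If $d\ge4$, take $t=1/N\to\infty$ in \eqref{compare}. By \eqref{speed}, $x(t)/t\to\ell$ along a subsequence. We obtain
\[
\int_1^2\int_{S^{d-1}}|e^{-i\lambda\omega\cdot\ell}-e^{-i\lambda}|^2|\alpha(\omega)|^2\,d\omega\,d\lambda=0 .
\]
Since $\omega\cdot\ell\ne1$ for almost every $\omega$, this forces $\alpha=0$, contradicting Step 1. Hence $\gamma^*>s_c-\frac12$ when $d\ge4$.
\end{proof}

\section{Soliton-like solution}

In this section $u$ is soliton-like. By Theorem \ref{decay} and interpolation, the set $\{\vec u^c(t)\}$ is precompact in $\cH^1\cap\cH$. In particular, $\{u^c(t)\}$ is precompact in $L^{p+1}$. The local existence time is uniform on $K$, so all limit points of $\{\vec u^c(t)\}$ generate global solutions.

\subsection{The velocity}

\begin{lemma}\label{velocity}
We have $\mu=1$ and $E>0$, and $\ell=P/E$ satisfies $|\ell|<1$. Moreover, $\frac{x(t)-x(t')}{t-t'}\to\ell$ uniformly as $|t-t'|\to\infty$, and
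\begin{equation}\label{positive}
\liminf_{T\to\infty}\frac1T\int_0^T\|u_t+\ell\cdot\nabla u\|_2^2\,dt>0 .
\end{equation}
\end{lemma}

\begin{proof}
Take any sequence of intervals with lengths $T_n\to\infty$. Translate in time and space so that they become $[0,T_n]$, with $x(0)=0$. Pass to a subsequence along which $x(T_n)/T_n$ converges to some $\ell$; by \eqref{speed}, $|\ell|\le1$. We may also assume that the averages $\av f=\lim T_n^{-1}\int_0^{T_n}\!\int f\,dx\,dt$ below exist.

Let $\chi_n=1-\psi_{4T_n}$. Multiply the first two laws in \eqref{laws} by $x_j\chi_n$ and the third by $\chi_n$, integrate, and divide by $T_n$. The energy is uniformly concentrated near $x(t)$, and so is $|u|^2/|x-x(t)|^2$ by Hardy's inequality. Hence the terms containing $\nabla\chi_n$ vanish in the limit, and $\int\chi_nuu_t\,dx=o(T_n)$. We obtain
\[
P=E\ell,\qquad\av{\partial_iu\,\partial_ju}+\delta_{ij}\av{\mathcal L}=P_i\ell_j,\qquad\av{u_t^2-|\nabla u|^2}=-(p+1)\av G .
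\]

Put $\mathfrak m=\frac{p-1}2\av G$. By compactness, $\int_t^{t+1}\!\int|u|^{p+1}$ is bounded below, since otherwise some element of $K$ would generate a solution vanishing on a time interval. So $\mathfrak m\ne0$, and $\mathfrak m$ has the sign of $\mu$. The third identity gives $\av{\mathcal L}=-\mathfrak m$. Therefore
\[
\av{u_t^2}=E-\mathfrak m,\qquad\av{u_t\nabla u}=-E\ell,\qquad\av{\partial_iu\,\partial_ju}=E\ell_i\ell_j+\mathfrak m\delta_{ij}.
\]
Testing the last identity on a vector orthogonal to $\ell$ shows that $\mathfrak m>0$, so $\mu=1$. Substituting these values into $\av{u_t^2-|\nabla u|^2}=-(2+2a)\mathfrak m$ gives
\[
E(1-|\ell|^2)=(2s_c-1)\mathfrak m>0 .
\]
Thus $E>0$, $|\ell|<1$, and $\ell=P/E$ does not depend on the sequence. Finally,
\[
\av{(u_t+\ell\cdot\nabla u)^2}=(1-|\ell|^2)\big(E(1-|\ell|^2)-\mathfrak m\big)=2(s_c-1)(1-|\ell|^2)\,\mathfrak m>0.\qedhere
\]
\end{proof}

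This already excludes the soliton in the defocusing case.

\subsection{Regularity and spatial decay}
Let $L_0=4/(1-|\ell|)$, let $R$ be large, and put $T=L_0R$. We work at an arbitrary time, which we translate to $0$, with $x(0)=0$. By Lemma \ref{velocity}, $T-|x(\pm T)|\ge2R$. Let $v_\pm=v^{\pm T,R}$, and define
\begin{align*}
\vec a_\pm&=-\int_0^{\pm\infty}\cW(-t)(0,F(v_\pm(t)))\,dt,\\
\vec z_\pm&=-\int_0^{\pm T}\cW(-t)\big(0,F(u(t))-F(v_\pm(t))\big)\,dt .
\end{align*}
We have $\vec z_\pm=(\vec u-\vec v_\pm)(0)-\cW(\mp T)(\vec u-\vec v_\pm)(\pm T)$. So $\vec z_\pm$ is bounded in $\cH$ and supported in $\{|x|\le R+2T\}$.

Apply Lemma \ref{norad} at time $\pm T$, with $\rho=|x(\pm T)|+R$, and return to time $0$ by Duhamel's formula and \eqref{transport}. Since $\rho-T\le-R$, we find that $h[\vec u(0)]=h[\vec a_\pm+\vec z_\pm]$ on $\{\pm s>-R\}$. These two half-lines cover $\R$. Take a smooth partition $1=\chi_++\chi_-$ with $\chi_\pm$ supported in $\{\pm s>-1\}$. Define $\Pi_\pm$ by $h[\Pi_\pm\vec f]=\chi_\pm(s/R)h[\vec f]$; only the operators $P_N\Pi_\pm$ will be used. Then
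\begin{equation}\label{inout}
P_N\vec u(0)=\sum_\pm P_N\Pi_\pm(\vec a_\pm+\vec z_\pm).
\end{equation}
By \eqref{planch} and the rescaled form of \eqref{kernel},
\begin{equation}\label{Pi}
B_N(\Pi_\pm\vec f)\lesssim\sum_{M\sim N}B_M(\vec f)+(NR)^{-n}\|\vec f\|_\cH\qquad(NR\ge1).
\end{equation}

Fix $s_1\in(\frac d2,s_c+\gamma_1)$. This is possible because $\gamma_1>a$.

\begin{lemma}\label{regular}
$\vec u\in L^\infty_t\cH^{s_1}$.
\end{lemma}

\begin{proof}
Fix $R$. Let $\bar c_N$ and $\bar D_N$ be the suprema over $t$ of $c_N$ and $D_N$, taken for $u$ on $[t-T,t+T]$ and for $v^{t,R}$ on $\R$. By stability, the corresponding nonlinearities form a precompact family in $L^1_t\dot H^{s_c-1}$, up to translations. Hence $\bar c_N$ is bounded and tends to $0$ as $N\to\infty$.

By \eqref{inout}, \eqref{Pi} and \eqref{cD}, for $N\ge1$,
\[
\sup_tB_N(\vec u(t))\lesssim N^{-n}+\sum_{M\sim N}\bar D_M .
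\]
The same bound holds for $\psi_R\vec u^c(t)$, because $1-\psi_R$ is a Schwartz function. Then \eqref{cD} and \eqref{E} give
\[
\bar c_N\lesssim N^{-n}+o(1)\,(\kappa*\bar c)_N\qquad(N\to\infty).
\]
Let $0<\gamma<\gamma_1$ and $w_N=\min(1,N^{-\gamma})+\epsilon$, so that $\kappa*w\lesssim w$. The finite quantity $\Theta=\sup_N\bar c_N/w_N$ then satisfies $\Theta\le C+\frac12\Theta$, with $C$ independent of $\epsilon$. Hence $\bar c_N\lesssim N^{-\gamma}$, and we take $\gamma>s_1-s_c$.
\end{proof}

Set $\cE_s(R)=\sup_t\|\psi_R\vec u^c(t)\|_{\cH^s}$ and $L=8L_0+4$. For small $\epsilon>0$, let $N_R$ be a dyadic number comparable to $R^{\epsilon-1}$.

\begin{lemma}\label{spatial}
For $1\le s\le s_1$, $\epsilon>0$ and large $R$,
\begin{gather}
\sup_t\|\psi_{LR}P_{>N_R}\vec u^c(t)\|_{\cH^s}\lesssim\cE_{s_c}(R)^{p-1}\cE_s(R)+R^{-n},\label{high}\\
\cE_s(R)\lesssim R^{-(s-\frac12)+\epsilon}.\label{tail}
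\end{gather}
Moreover, there is $\delta>0$ such that
\begin{equation}\label{potential}
|F'(u(t,x))|\lesssim\av{x-x(t)}^{-2-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
We estimate the terms of \eqref{inout}. Since $-\gamma_0<s-s_c<\gamma_1$, Schur's test, \eqref{cD} and \eqref{Esmall} give
\[
\|\vec a_\pm\|_{\cH^s}\lesssim\cE_{s_c}(R)^{p-1}\cE_s(R).
\]
By \eqref{Pi} and \eqref{cut}, the contribution of $\vec a_\pm$ to \eqref{high} is acceptable.

For $\vec z=\vec z_\pm=(z_0,z_1)$, the distribution $h[\vec z]$ is a superposition of derivatives of $\delta(s-y\cdot\omega)$. Multiply by $\chi_\pm(s/R)$ and integrate by parts in $s$. This shows that each component of the Fourier transform of $\Pi_\pm\vec z$ is a finite linear combination of terms
\[
|\xi|^jR^{-l}\int e^{-iy\cdot\xi}\,\chi_\pm^{(l)}\Big(\varsigma\,\frac{y\cdot\xi}{R|\xi|}\Big)z_i(y)\,dy,\qquad\varsigma=\pm1,
\]
with bounded integers $j$ and $l\ge0$. Since $|y|\le(2L_0+1)R$, the amplitudes are homogeneous symbols in $\xi$, uniformly in $y$ and $R$. On the support of $\psi_{LR}$ we have $|x|\ge2|y|$. Integration by parts in $\xi$ then bounds $P_N\Pi_\pm\vec z$ and its derivatives there by
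\[
(N+N^{-1})^C(N|x|)^{-n}\|\vec z\|_{L^1},
\]
with $C$ independent of $n$. We have $\|\vec z\|_{L^1}\lesssim R^C$, and $NR\gtrsim(R+N)^\epsilon$ for $N>N_R$. The sum over these $N$ is therefore $O(R^{-n})$ in $\cH^s$. This proves \eqref{high}.

For $\sigma\in(\frac12,1)$, Theorem \ref{decay} and \eqref{cut} give $\|\psi_{LR}P_{\le N_R}\vec u^c\|_{\cH^s}\lesssim N_R^{s-\sigma}$. Taking $\sigma$ close to $\frac12$ and renaming $\epsilon$, we find
\[
\cE_s(LR)\le C\cE_{s_c}(R)^{p-1}\cE_s(R)+CR^{-(s-\frac12)+\epsilon}.
\]
The function $\cE_s$ is bounded by Lemma \ref{regular}, and $\cE_{s_c}(R)\to0$. Iterating along the sequence $L^jR$ gives \eqref{tail}.

Finally, $\|f\|_\infty\lesssim\|f\|_{\dot H^1}^\theta\|f\|_{\dot H^{s_1}}^{1-\theta}$, where $\theta+(1-\theta)s_1=\frac d2$. Hence $|u|\lesssim\av{x-x(t)}^{-\frac{d-1}2+\epsilon}$. This implies \eqref{potential}, because $\frac{d-1}2>a$.
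\end{proof}

\subsection{The center}

\begin{lemma}\label{center}
$\sup_t|x(t)-\ell t|<\infty$.
\end{lemma}

\begin{proof}
Let $e^c(t,y)=e(t,x(t)+y)$. Multiply the first law in \eqref{laws} by $x(1-\psi_\rho(x))$, integrate, and let $\rho\to\infty$ with $t$ fixed. The multiplier has bounded gradient and equals $x$ for $|x|\le\rho/2$. By dominated convergence,
\[
E\,(x(t)-x(0))-Pt=-\lim_{\rho\to\infty}\int y\,(1-\psi_\rho(y))\big(e^c(t,y)-e^c(0,y)\big)\,dy .
\]
It suffices to show that $\int_{|y|>LR}|e^c(t)-e^c(0)|\,dy\lesssim R^{-1-\delta}$ for some $\delta>0$, uniformly in $t$.

By \eqref{tail}, $\cE_{s_c}(R)\lesssim R^{-1/2}$. Use \eqref{diff} for the low frequencies and \eqref{high} for the high ones. If $\epsilon$ is small, we get
\[
\|\psi_{LR}(\vec u^c(t)-\vec u^c(0))\|_{\cH^1}\lesssim N_R^{1-\sigma_0}+R^{-\frac{p-1}2-\frac12+\epsilon}\lesssim R^{-\frac12-2\delta}
\]
for some $\delta>0$. Since $\cE_1(LR)\lesssim R^{-\frac12+\delta}$, Cauchy--Schwarz gives the required bound for the quadratic part of $e$. For the potential part, H\"older's and Sobolev's inequalities give
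\[
\int_{|y|>R}|u^c|^{p+1}\,dy\lesssim\cE_{s_c}(R)^{p-1}\cE_1(R)^2\lesssim R^{-1-\delta}.\qedhere
\]
\end{proof}

\subsection{Rigidity}
The following estimate is proved in the Appendix. Its essential feature is that the constant does not depend on $\tau$.

\begin{lemma}\label{carleman}
Let $\tau\in\R\setminus\{0\}$, $\beta>2$ and $\vartheta=\operatorname{dist}(\beta,\frac12\mathbb Z)>0$. If $w,f\in L^2(\R^d)$ and $(\Delta+\tau^2)w=f$, then
\[
\big\||z|^{\beta-2}w\big\|_2\le\frac2{(\beta-1)\vartheta}\big\||z|^\beta f\big\|_2 .
\]
\end{lemma}

\begin{proposition}\label{soliton}
There is no soliton-like solution.
\end{proposition}

\begin{proof}
By Lemma \ref{center} we may take $x(t)=\ell t$. Let $\cK$ be the closure of $\{\vec u^c(t)\}$, a compact subset of $\cH\cap\cH^1$. In the coordinates $y=x-\ell t$, (NLW) defines a continuous flow $\Psi_t$ on $\cK$. Let $\mathbb P$ be a weak limit of the measures $T^{-1}\int_0^T\delta_{\vec u^c(t)}\,dt$ as $T\to\infty$. It is an invariant probability measure, and we write $\mathbb E$ for its expectation.

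For $\vec f\in\cK$, put $w=f_1+\ell\cdot\nabla f_0$ and $V=F'(f_0)$. By \eqref{positive} and \eqref{potential},
\begin{equation}\label{two}
0<\mathbb E\|w\|_2^2<\infty,\qquad|V(y)|\le C\av y^{-2-\delta}.
\end{equation}
If $U(t)$ is the first component of $\Psi_t\vec f$, then $w(\Psi_t\vec f)=\partial_tU(t)$. Differentiating the equation for $U$, we find that along every trajectory
\begin{equation}\label{lin}
\big((\partial_t-\ell\cdot\nabla)^2-\Delta\big)w=Vw
\end{equation}
in the sense of distributions.

The operators $g\mapsto g\circ\Psi_t$ form a strongly continuous unitary group on the separable space $L^2(\mathbb P)$. By the spectral theorem, a unitary map $\mathcal U:L^2(\mathbb P)\to L^2(\Xi)$ turns this group into multiplication by $e^{it\tau}$, for some $\sigma$-finite measure space $\Xi$ and some real function $\tau$ on $\Xi$. Extend $\mathcal U$ to $L^2(\R^d)$-valued functions. The extension commutes with multiplication by functions of $y$, so it preserves weighted $L^2$ norms.

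Let $\tilde w=\mathcal Uw$ and $\tilde f=\mathcal U(Vw)$. Test \eqref{lin} against $e^{-t^2}\varphi(y)$, with $\varphi$ in a countable dense set of test functions, and apply $\mathcal U$. This gives
\[
\big((i\tau-\ell\cdot\nabla)^2-\Delta\big)\tilde w=\tilde f\qquad\text{almost everywhere on }\Xi .
\]
We also have $T^{-1}\int_0^T\av{w\circ\Psi_t,\varphi}\,dt=T^{-1}\av{U(T)-U(0),\varphi}$, which tends to $0$ uniformly on $\cK$. Hence $\tilde w=0$ almost everywhere on $\{\tau=0\}$.

Rotate so that $\ell=|\ell|e_1$. Put $\gamma=(1-|\ell|^2)^{-1/2}$ and $z=(\gamma y_1,y_2,\dots,y_d)$. Then
\[
(i\tau-\ell\cdot\nabla)^2-\Delta=-e^{-i\tau\gamma|\ell|z_1}(\Delta_z+\gamma^2\tau^2)e^{i\tau\gamma|\ell|z_1}.
\]
We apply Lemma \ref{carleman} where $\tau\ne0$, integrate over $\Xi$, and undo $\mathcal U$. For $\beta>2$ with $\beta\notin\frac12\mathbb Z$, we obtain
\begin{equation}\label{final}
\mathbb E\big\||z|^{\beta-2}w\big\|_2^2\le\frac4{(\beta-1)^2\vartheta^2}\,\mathbb E\big\||z|^\beta Vw\big\|_2^2 .
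\end{equation}

Suppose that $\mathbb E\|\av z^\alpha w\|_2^2<\infty$ for some $\alpha\ge0$. By \eqref{two}, the right side of \eqref{final} is then finite for $\beta\le\alpha+2+\delta$, so we may increase $\alpha$ by $\delta/2$. Starting from $\alpha=0$, we find that all these moments are finite. Now take $\beta\in\frac14+\mathbb N$ large. Since $|z|^2|V|$ is bounded, the right side of \eqref{final} is at most half of the left side. Hence $w=0$ almost surely, which contradicts \eqref{two}.
\end{proof}

\section{Low-to-high frequency cascade solution}

\begin{proposition}\label{cascade}
There is no low-to-high frequency cascade solution.
\end{proposition}

\begin{proof}
Choose $t_n^\pm\to\pm\infty$ with $N(t_n^\pm)\to\infty$. Then $\vec u^c(t_n^\pm)\rightharpoonup0$ in $\cH$, so \eqref{diff} implies that $\vec u\in L^\infty_t\cH^{\sigma_0}$.

Let $\sigma_0<s<s_c$ and $\epsilon>0$. The frequencies above $\epsilon N(t_n^\pm)$ contribute $o(1)$ to $\|\vec u(t_n^\pm)\|_{\cH^s}$ as $n\to\infty$. The remaining frequencies are bounded in $\cH^{\sigma_0}$, and by compactness they are small in $\cH$ as $\epsilon\to0$, uniformly in $n$. Interpolation gives $\|\vec u(t_n^\pm)\|_{\cH^s}\to0$.

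Taking $s=1$ and $s=\frac d2-\frac d{p+1}$ shows that $E=0$. Taking $s=\frac12$ shows that $\av{u,u_t}(t_n^\pm)\to0$. Integrating \eqref{virial} over $[t_n^-,t_n^+]$ now gives $u\equiv0$, which is impossible.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{three} and Propositions \ref{finite}, \ref{soliton} and \ref{cascade}.

\appendix
\section{}

\subsection{Proof of Theorem \ref{three}}
Let $\Lambda(A)$ be the supremum of $\|u\|_{Y(I)}$ over all solutions on compact intervals with $\sup_I\|\vec u\|_\cH\le A$. If $\Lambda$ is everywhere finite, Theorem \ref{main} follows from Section 4. Otherwise
\[
A_c=\sup\{A:\Lambda(A)<\infty\}\in(0,\infty).
\]

\begin{lemma}\label{PS}
Let $u_n$ be solutions on $[\alpha_n,\beta_n]\ni0$ with $\limsup_n\|\vec u_n\|_{L^\infty_t\cH}\le A_c$. Suppose that their $Y$ norms on $[\alpha_n,0]$ and on $[0,\beta_n]$ both tend to infinity. Then a subsequence of $\vec u_n(0)$ converges in $\cH$ modulo scaling and translation.
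\end{lemma}

\begin{proof}
We may assume that $\|\vec u_n(0)\|_\cH\to A_0$. Apply the profile decomposition of \cite{BG} and \cite[Theorem 1.1]{B1} to $|\nabla|^{s_c-1}\vec u_n(0)$. Along a subsequence, there are free waves $V^j$ and $w_n^J$ such that
\[
\vec u_n(0)=\sum_{j\le J}\vec V_n^j(0)+\vec w_n^J(0),\qquad V_n^j=(\epsilon_n^j)^{-a}V^j\Big(\frac{t-t_n^j}{\epsilon_n^j},\frac{x-x_n^j}{\epsilon_n^j}\Big).
\]
The parameters are orthogonal: for $i\ne j$,
\[
\frac{\epsilon_n^i}{\epsilon_n^j}+\frac{\epsilon_n^j}{\epsilon_n^i}+\frac{|t_n^i-t_n^j|+|x_n^i-x_n^j|}{\epsilon_n^j}\to\infty .
\]
The squared $\cH$ norms decouple asymptotically, and
\[
\lim_J\limsup_n\big\||\nabla|^{s_c-1}w_n^J\big\|_{L^{2(d+1)/(d-2)}_{t,x}}=0.
\]
Because $(p,r)$ is interior to the admissible range, interpolation with the Strichartz estimates gives the same smallness of $w_n^J$ in $Y(\R)$. Smallness and orthogonality imply that $w_n^J$ tends weakly to zero in the frame of each $j\le J$.

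We may assume that $-t_n^j/\epsilon_n^j\to\tau^j\in[-\infty,\infty]$. Let $U^j$ be the maximal solution that agrees with $V^j$ at time $\tau^j$, asymptotically if $\tau^j$ is infinite. Let $U_n^j$ be its rescaling. There is $J_0$ such that $U^j$ is small for $j>J_0$, with $\sum_{j>J_0}\|U^j\|_Y^2<\infty$.

Fix a small $\epsilon>0$. Let $T_n\le\beta_n$ be the largest time such that every $U_n^j$ with $j\le J_0$ exists on $I_n=[0,T_n]$ and has $Y(I_n)$ norm at most $\Lambda(A_c-\epsilon)+1$. We claim that, along a subsequence and for each $J$,
\begin{equation}\label{super}
\limsup_n\Big\|\sum_{j\le J}U_n^j\Big\|_{Y(I_n)}\le C_\epsilon,\qquad\Big\|F\Big(\sum_{j\le J}U_n^j\Big)-\sum_{j\le J}F(U_n^j)\Big\|_{L^1(I_n;\dot H^{s_c-1})}\to0 .
\end{equation}
Indeed, the restrictions of $U^j$ to the rescaled intervals converge in $Y(\R)$ along a subsequence. By \eqref{lip}, we may replace the limits by functions in $C_c^\infty(\R^{1+d})$. Put $i$ and $j$ in the same group if their scales are comparable and $|t_n^i-t_n^j|/\epsilon_n^j$ is bounded. Within a group the profiles separate in space. Their supports are then eventually disjoint, and since $r\ge2$, the squared $Z$ norm of their sum is asymptotically at most the sum of the squared norms. For different groups, the functions $t\mapsto\|U_n^j(t)\|_Z$ are asymptotically orthogonal in $L^p_t$. Together with \eqref{lip} and $p>2$, this proves \eqref{super}.

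By \eqref{super}, \eqref{lip} and stability, $u_n$ is bounded in $Y(I_n)$, and
\begin{equation}\label{approx}
\lim_J\limsup_n\Big\|\vec u_n-\sum_{j\le J}\vec U_n^j-\vec w_n^J\Big\|_{L^\infty(I_n;\cH)}=0 .
\end{equation}
Hence $T_n<\beta_n$ for large $n$. So for some $j\le J_0$, along a subsequence, $\|U_n^j\|_{Y(I_n)}>\Lambda(A_c-\epsilon)$. It follows that $\|\vec U_n^j(s_n)\|_\cH>A_c-\epsilon$ for some $s_n\in I_n$.

For each $i$, along a subsequence, the rescaled time $(s_n-t_n^i)/\epsilon_n^i$ either converges in the lifespan of $U^i$ or tends to an end at which $U^i$ scatters. So $\vec U_n^i(s_n)$ equals, up to $o(1)$, the value at $s_n$ of a fixed free wave rescaled by the $i$-th parameters. The terms in \eqref{approx} are therefore asymptotically orthogonal at time $s_n$, and
\[
\limsup_J\limsup_n\Big(\sum_{i\le J,\,i\ne j}\|\vec U_n^i(s_n)\|_\cH^2+\|\vec w_n^J\|_\cH^2\Big)\le2A_c\epsilon .
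\]
The small data theory transfers this bound to time $0$, giving $A_0^2-\|\vec V^j\|_\cH^2\lesssim\epsilon$.

Since $\epsilon$ is arbitrary and $j\le J_0$, some profile has norm $A_0$. Thus $\vec u_n(0)=\vec V_n^j(0)+o(1)$ in $\cH$. If $\tau^j$ were infinite, the free evolution of $\vec u_n(0)$ would be small in $Y$ in one time direction, contrary to the hypothesis. So $\tau^j$ is finite, and the lemma follows.
\end{proof}

Let $\cM$ be the set of data whose maximal solution is bounded by $A_c$ in $\cH$ and has infinite $Y$ norm in both time directions. It is invariant under the flow and the symmetries, and it is closed by stability. Choose solutions bounded by $A_c+\frac1n$ whose $Y$ norms tend to infinity, and center them in time so that Lemma \ref{PS} applies. By stability the limit lies in $\cM$, so $\cM\ne\emptyset$. Lemma \ref{PS} also shows that $\cM$ is compact modulo scaling and translation.

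For $\vec f\ne0$, define $N(\vec f)$ by $\|e^{\Delta/N^2}\vec f\|_\cH=\frac12\|\vec f\|_\cH$. This function is continuous and covariant under scaling. Hence $\cM_1=\cM\cap\{N=1\}$ is compact modulo translation. For small $c>0$, the set
\[
K=\{\vec f\in\cM_1:|e^\Delta\vec f(0)|\ge c\}
\]
is compact and contains a translate of each element of $\cM_1$. So every solution with data in $\cM$ is almost periodic, with $N(t)=N(\vec u(t))$.

If one of these solutions is not global, we are in the first scenario, after reversing time if necessary. Suppose that all of them are global, and fix one. By compactness of $K$, for each $n$ there is $C_n$ such that
\[
N(t)\le C_nN(t_0)\qquad\text{whenever }|t-t_0|\le n/N(t_0).
\]
We claim that there is $t_n$ with $N(t)\ge\frac12N(t_n)$ for $|t-t_n|\le n/N(t_n)$. The proof is a doubling argument, as in \cite{PQS}. If the claim fails, there are times $\tau_i$ with $N(\tau_{i+1})<\frac12N(\tau_i)$ and $|\tau_{i+1}-\tau_i|\le n/N(\tau_i)$. Then $|\tau_i-\tau_0|\le n/N(\tau_i)$, while $N(\tau_0)>2^iN(\tau_i)$. This is impossible for large $i$.

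Rescaling around $t_n$ and passing to a limit in $K$, we obtain a solution in $\cM$ with $\inf N(t)\ge\frac12$. If $N(t)$ is unbounded in both time directions, a rescaling of this solution is a cascade. Otherwise, a further limit of translates has $N(t)\sim1$ on $\R$, and it is soliton-like after enlarging $K$. \qed

\subsection{Proof of Lemma \ref{carleman}}
We may assume that $|z|^\beta f\in L^2$. Expand in spherical harmonics and multiply the coefficients by $r^{(d-1)/2}$. It suffices to treat $w,f\in L^2(0,\infty)$ with
\[
w''+\big(\tau^2-\tfrac{\nu^2-1/4}{r^2}\big)w=f,\qquad0<\nu\in\tfrac12\mathbb Z .
\]

The homogeneous solutions are combinations of $\sqrt rJ_\nu(|\tau|r)$ and $\sqrt rY_\nu(|\tau|r)$. They are bounded for $r\ge1$ together with their derivatives, and no nonzero one lies in $L^2(1,\infty)$. Variation of parameters from infinity therefore gives
\[
|w(r)|+|w'(r)|\lesssim_{\tau,\nu}\int_r^\infty|f|\qquad(r\ge1).
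\]
By Hardy's inequality, $r^{\beta-1}w$ and $r^{\beta-1}w'$ lie in $L^2(1,\infty)$. The original function lies in $H^2(\R^d)$, so $r^{\beta-2}w$ and $r^{\beta-1}w'$ lie in $L^2(0,1)$. The errors produced by dyadic cutoffs near $0$ and $\infty$ thus tend to zero in $L^2(r^{2\beta}dr)$. We may therefore assume that $w$ has compact support in $(0,\infty)$.

Put $r=e^s$, $\gamma=\beta-1$ and $W=r^{\gamma-1/2}w$. Then
\[
g:=W''-2\gamma W'+(\gamma^2-\nu^2+\tau^2e^{2s})W=r^{\gamma+3/2}f .
\]
In $L^2(ds)$ we have $\|W\|=\|r^{\beta-2}w\|_{L^2(dr)}$ and $\|g\|=\|r^\beta f\|_{L^2(dr)}$. Separate the term $-2\gamma W'$ from the rest, expand the square, and integrate by parts in the cross term. This gives
\[
\|g\|^2\ge4\gamma^2\|W'\|^2+4\gamma\|\tau e^sW\|^2 .
\]
On the other hand,
\[
\operatorname{Re}\av{g,W}=-\|W'\|^2+(\gamma^2-\nu^2)\|W\|^2+\|\tau e^sW\|^2 .
\]
Since $|\gamma^2-\nu^2|\ge\gamma\vartheta$ and $\gamma>1$, we conclude that
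\[
\gamma\vartheta\|W\|^2\le\|g\|\|W\|+\tfrac1{4\gamma}\|g\|^2 .
\]
This implies $\|W\|\le\frac2{\gamma\vartheta}\|g\|$. \qed

\begin{thebibliography}{99}
\bibitem{AS} S. Alexakis and V. Schlue, Non-existence of time-periodic vacuum spacetimes, J. Differential Geom. 108 (2018).
\bibitem{ASS} S. Alexakis, V. Schlue and A. Shao, Unique continuation from infinity for linear waves, Adv. Math. 286 (2016).
\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999).
\bibitem{B1} A. Bulut, Maximizers for the Strichartz inequalities for the wave equation, Differential Integral Equations 23 (2010); arXiv:0905.1678.
\bibitem{B2} A. Bulut, Global well-posedness and scattering for the defocusing energy-supercritical cubic nonlinear wave equation, J. Funct. Anal. 263 (2012); arXiv:1006.4168.
\bibitem{B3} A. Bulut, The defocusing energy-supercritical cubic nonlinear wave equation in dimension five, Trans. Amer. Math. Soc. 367 (2015).
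\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.
\bibitem{CK} G. Camliyurt and C. E. Kenig, Scattering for radial bounded solutions of focusing supercritical wave equations in odd dimensions, arXiv:2201.04710.
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences, arXiv:2612.11685.
\bibitem{CL} R. C\^ote and C. Laurent, On the set of non radiative solutions for the energy critical wave equation, arXiv:2406.14932.
\bibitem{DL} B. Dodson and A. Lawrie, Scattering for radial, semi-linear, super-critical wave equations with bounded critical norm, Arch. Ration. Mech. Anal. 218 (2015).
\bibitem{DKM1} T. Duyckaerts, C. E. Kenig and F. Merle, Scattering for radial, bounded solutions of focusing supercritical wave equations, Int. Math. Res. Not. (2014).
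\bibitem{DKM2} T. Duyckaerts, C. E. Kenig and F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016).
\bibitem{DR} T. Duyckaerts and T. Roy, Blow-up of the critical Sobolev norm for nonscattering radial solutions of supercritical wave equations on $\R^3$, Bull. Soc. Math. France 145 (2017).
\bibitem{DY} T. Duyckaerts and J. Yang, Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations, Anal. PDE 11 (2018).
\bibitem{Enss} V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, Comm. Math. Phys. 61 (1978).
\bibitem{GOV} J. Ginibre, T. Ozawa and G. Velo, On the existence of the wave operators for a class of nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994).
\bibitem{GV} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
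\bibitem{Kato} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, Comm. Pure Appl. Math. 12 (1959).
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{KM1} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008).
\bibitem{KM2} C. E. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, Amer. J. Math. 133 (2011).
\bibitem{KTV} R. Killip, T. Tao and M. Visan, The cubic nonlinear Schr\"odinger equation in two dimensions with radial data, J. Eur. Math. Soc. 11 (2009).
\bibitem{KV0} R. Killip and M. Visan, The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher, Amer. J. Math. 132 (2010).
\bibitem{KV1} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, Trans. Amer. Math. Soc. 363 (2011).
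\bibitem{KV2} R. Killip and M. Visan, The radial defocusing energy-supercritical nonlinear wave equation in all space dimensions, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{Lev} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{MWZ} C. Miao, Y. Wu and J. Zheng, The defocusing energy-supercritical nonlinear wave equation in $\R^4$, preprint.
\bibitem{NO} M. Nakamura and T. Ozawa, Low energy scattering for nonlinear Schr\"odinger equations in fractional order Sobolev spaces, Rev. Math. Phys. 9 (1997).
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems I, Duke Math. J. 139 (2007).
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.
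\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, Minimal-mass blowup solutions of the mass-critical NLS, Forum Math. 20 (2008).
\end{thebibliography}
\end{document}
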